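\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[]{The Strominger system with five-branes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\flux}{\operatorname{flux}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

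\begin{document}

\begin{abstract}
We solve the Strominger system on a Calabi-Yau threefold $X$ for stable bundles $E$ whose anomaly $c_2(X)-c_2(E)$ is the class of a smooth curve of genus at least two. The curve enters the equations as a five-brane source. The solutions are complete on its complement and lie in the square of a prescribed K\"ahler class. Along the end, the metric on the curve follows the Ricci flow.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact complex threefold with a holomorphic volume form $\Omega$, and let $E\to X$ be a holomorphic vector bundle with $c_1(E)=0$. Let $W=\sum m_jC_j$ be an effective cycle of curves, with current of integration $\delta_W$. We look for a hermitian metric $\omega$, and for bundle metrics $h$ on $T^{1,0}X$ and $H$ on $E$, whose Chern curvatures satisfy
\be\label{sys1}
\omega^2\wedge R_h=0,\qquad \omega^2\wedge F_H=0,\qquad d(|\Omega|_\omega\,\omega^2)=0,
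\ee
\be\label{sys2}
\ddb\omega=\alpha'\big(\Tr R_h\wedge R_h-\Tr F_H\wedge F_H-8\pi^2\delta_W\big).
\ee
For $W=0$ this is the system of Strominger \cite{Strom} and Hull \cite{Hull} with an instanton on the tangent bundle, which is the version that implies the heterotic equations of motion \cite{Ivanov}. It can be solved only if $c_2(E)=c_2(X)$. Under that hypothesis, solutions on K\"ahler threefolds were found by Li-Yau \cite{LY} and Andreas and Garcia-Fernandez \cite{AGF}. Collins-Picard-Yau \cite{CPY} showed that the balanced class $[|\Omega|_\omega\omega^2]$ can be prescribed to be the square of a K\"ahler class.

The equality $c_2(E)=c_2(X)$ is very restrictive, and string theory does not require it. The condition used in heterotic compactifications is that
\be\label{anomaly}
c_2(X)-c_2(E)=[W]\in H^4(X,\mathbb R)
\ee
be effective, the difference being carried by five-branes wrapped on $W$ \cite{Witten,DLOW}; see also \cite{TsengYau}. The resulting equation (\ref{sys2}) is not a perturbation of the Calabi-Yau equation, however small $\alpha'$ may be. Already for a straight five-brane in flat space, the source lies at infinite distance, at the end of a throat \cite{CHS}. To our knowledge, no solution with $W\neq0$ was known on a compact threefold of holonomy $SU(3)$.

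Call a smooth connected curve $C\subset X$ \emph{admissible} in either of two cases:
\begin{itemize}
\item $C$ has genus at least two;
\item $C$ has genus one, and its normal bundle, $T^{1,0}X|_C$ and $E|_C$ are polystable.
\end{itemize}
In the first case nothing is assumed about these three bundles. Our main theorem says that (\ref{anomaly}) is sufficient for such curves.

\begin{thm}\label{main}
Let $X$ be a compact simply connected threefold with a holomorphic volume form $\Omega$ and a K\"ahler Ricci-flat metric $\hat\omega$, normalized by $|\Omega|_{\hat\omega}=1$. Let $E$ be a direct sum, possibly empty, of $[\hat\omega]$-stable bundles with $c_1=0$. Suppose that (\ref{anomaly}) holds for $W=\sum m_jC_j$, where $m_j>0$ and the $C_j$ are disjoint admissible curves.

Then for all sufficiently small $\alpha'>0$ there is a smooth solution $(\omega,h,H)$ of (\ref{sys1}), (\ref{sys2}) on $X\setminus\bigcup C_j$ such that $\omega$ is complete. The forms $\omega$, $|\Omega|_\omega\omega^2$, $\Tr R_h\wedge R_h$ and $\Tr F_H\wedge F_H$ are integrable on $X$. Equation (\ref{sys2}) holds on all of $X$ in the sense of currents, and $|\Omega|_\omega\omega^2$ is a closed current with
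\[
[\,|\Omega|_\omega\,\omega^2]=[\hat\omega^2]\in H^{2,2}(X,\mathbb R).
\]
\end{thm}

The proof also describes the solutions. Let $C$ be a component of $W$ of multiplicity $m$, with normal bundle $p:N\to C$. We identify a neighborhood of $C$ with a neighborhood of the zero section by the normal exponential map. A metric $\gamma$ on $N$ defines a flat K\"ahler form $\omega_\gamma$ on the fibers, which we extend by zero on the horizontal spaces of its Chern connection.

\begin{thm}\label{end}
As $\alpha'\to0$, the solutions converge on compact subsets of $X\setminus\bigcup C_j$ to the Calabi-Yau metric and the Hermitian-Yang-Mills metrics. Near $C$ there is a path of metrics $\gamma(\tau)$ on $N$ such that the equation $|v|^2_{\gamma(\tau)}=\alpha'e^{-\tau}$ defines a proper function $\tau\geq0$ on the end $\{0<|v|_{\hat\omega}^2\leq\alpha'\}$. As $\alpha'\to0$ we have, uniformly on this end,
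\[
\omega=(1+o(1))\Big(p^*\omega_C(2m\alpha'\tau)+\big(1+2m\,e^{\tau}\big)\,\omega_{\gamma(\tau)}\Big),
\]
where $\omega_C(t)$ solves $\del_t\omega_C=-{\rm Ric}(\omega_C)$ with $\omega_C(0)=\hat\omega|_C$.
\end{thm}

Thus the end is a bundle of $3$-spheres of fixed size over $[0,\infty)\times C$, and the distance along it is the time of the Ricci flow on $C$. This explains the hypothesis on the genus, since on a rational curve the flow becomes extinct. In \S\ref{rational} we show that a $(-1,-1)$-curve carries no five-brane with decaying curvature terms.

\begin{rk}
When $W=0$, Theorem \ref{main} is the result of \cite[\S3.2]{CPY}. That paper also treats the system in which $R_h$ is replaced by the Chern curvature of $\omega$, which we do not consider here. Solutions with large torsion are usually obtained from an ansatz, as for the torus bundles of Fu-Yau \cite{FY} and the non-compact cohomogeneity one solutions of \cite{MN,FGF}. The idea that the geometry near a wrapped brane uniformizes the curve is due, for M5-branes and D3-branes, to Anderson-Beem-Bobev-Rastelli \cite{ABBR}.
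\end{rk}

We take $\Psi=\frac12|\Omega|_\omega\omega^2$ as the unknown. As in DeTurck's trick, we first solve an elliptic system for a form $\Psi$ which need not be closed, and recover $d\Psi=0$ afterwards. The main difficulty is that the end is infinitely long and has slowly varying modes, which need not decay. These are the flux through the $3$-spheres and the metrics on $N$, $T^{1,0}X|_C$ and $E|_C$. We remove the first by adding to the equation a term which turns out to vanish. The others are fed back, as a forcing term, into the flow which defines the approximate solution. This device is modeled on the ``nudging'' used in data assimilation \cite{AOT}. After these two modifications the linearized operator has a uniformly bounded inverse.

\section{The model solution}

\subsection{Setup}
Put $\alpha'=\epsilon^2$, and replace $\hat\omega$ and $\Omega$ by $\epsilon^{-2}\hat\omega$ and $\epsilon^{-3}\Omega$. It is then enough to solve the system with $\alpha'=1$ and to multiply $\omega$ by $\epsilon^2$ at the end. The same construction is made near each component of $W$, so we write it for $W=mC$ and put
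\[
k=2m.
\]

Since $X$ is simply connected, it is projective, it has no holomorphic vector fields, and $T^{1,0}X$ is stable. We regard $\bH=(h,H)$ as a block diagonal metric on the sum of stable bundles $\bE=T^{1,0}X\oplus E$, and write
\[
\rho(\bH)=\Tr R_h\wedge R_h-\Tr F_H\wedge F_H,\qquad i\Lambda_\omega F_{\bH}=-g^{j\bar l}\del_{\bar l}(\del_j\bH\,\bH^{-1}).
\]
Let $\hat\bH$ be the Hermitian-Yang-Mills metric \cite{Don,UY}. All our endomorphisms of $\bE$ are block diagonal with trace-free blocks. All our metrics have the same determinant as $\hat\bH$ on each block.

There are three small parameters, chosen in the order $\delta$, $\mu$, $\epsilon$. Constants $C$ are independent of all three. Constants $C_\mu$ may depend on $\delta$ and $\mu$, and $o(1)$ refers to $\epsilon\to0$ with $\delta,\mu$ fixed. We use the following auxiliary objects.
\begin{itemize}
\item A smooth non-decreasing cutoff $\chi$, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$.
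\item A smooth non-increasing weight $w(\tau)$, equal to $1$ for $\tau\leq0$ and to $(1+\mu\tau)^{-9/8}$ for $\tau\geq1$.
\item The convolution operator $S$ on $\mathbb R\times\mathbb C$ defined by a smooth probability density which is supported in the unit ball, is radial in $z$, and has non-negative Fourier transform.
\end{itemize}

\subsection{The anomaly equation}
In coordinates with $\Omega=dz^1\wedge dz^2\wedge dz^3$, we identify a $(2,2)$-form $\Gamma$ with a tensor $\Gamma^{j\bar l}$ by
\[
\Gamma\wedge i\,dz^j\wedge d\bar z^l=\Gamma^{j\bar l}\,\textstyle\prod_n i\,dz^n\wedge d\bar z^n .
\]
A real form $\Gamma$ is closed exactly when the vector field $(\Div\Gamma)^j=\del_{\bar l}\Gamma^{j\bar l}$ vanishes. The form $\Psi=\frac12|\Omega|_\omega\omega^2$ has components $(\det g)^{1/2}g^{j\bar l}$. Hence every positive $\Psi$ comes from a unique $\omega$, and $g$ is the cofactor matrix of $\Psi$. We put $\hat\Psi=\frac12\hat\omega^2$.

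\begin{lem}\label{identities}
Let $\Psi>0$ and $V=\Div\Psi$. Then $\ddb\omega=\Q(\Psi)+\mathcal G(V)$, where
\begin{align*}
\Q(\Psi)^{n\bar l}&=\Psi^{i\bar j}\del_i\del_{\bar j}\Psi^{n\bar l}-\del_i\Psi^{n\bar j}\,\del_{\bar j}\Psi^{i\bar l},\\
\mathcal G(V)^{n\bar l}&=(V^i\del_i+\bar V^j\del_{\bar j}+\del_iV^i)\Psi^{n\bar l}-\Psi^{i\bar l}\del_iV^n-\Psi^{n\bar j}\del_{\bar j}\bar V^l-V^n\bar V^l .
\end{align*}
Moreover
\be\label{bianchi}
(\Div\Q(\Psi))^n=(\mathcal P_\Psi V)^n:=\Psi^{i\bar j}\del_i\del_{\bar j}V^n-\del_i\Psi^{n\bar j}\,\del_{\bar j}V^i .
\ee
At $\hat\Psi$, the linearization of $\Q$ is $-\Delta_{\bar\del}$, and $\mathcal P_{\hat\Psi}=-\bar\del^\dagger\bar\del$.
\end{lem}

\begin{proof}
Since $g$ is the cofactor matrix of $\Psi$, we have
\[
(\ddb\omega)^{n\bar l}=\del_i\del_{\bar j}\big(\Psi^{n\bar l}\Psi^{i\bar j}-\Psi^{n\bar j}\Psi^{i\bar l}\big),
\]
and the product rule gives the first identity. In $\del_{\bar l}\Q^{n\bar l}$, the terms $\del_{\bar l}\Psi^{i\bar j}\del_i\del_{\bar j}\Psi^{n\bar l}$ and $-\del_i\del_{\bar l}\Psi^{n\bar j}\del_{\bar j}\Psi^{i\bar l}$ cancel, which leaves (\ref{bianchi}). In normal coordinates for $\hat\omega$, the linearization of $\Q$ is $\hat g^{i\bar j}\nabla_i\nabla_{\bar j}u^{n\bar l}+\hat R_{i\bar j}{}^{n\bar l}u^{i\bar j}$. This is the Weitzenb\"ock formula for $-\Delta_{\bar\del}$ on a Ricci-flat manifold. In the same coordinates $\mathcal P_{\hat\Psi}=\hat g^{i\bar j}\nabla_i\nabla_{\bar j}$.
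\end{proof}

The expression $\mathcal G(V)$ is built from Lie derivatives, so $\mathcal G$ and $\Q$ are globally defined real $(2,2)$-forms. They do not change if $\Omega$ is multiplied by a constant and $\omega$ is kept fixed. The operator $\Q$ is that of Ustinovskiy's Hermitian curvature flow \cite{Ust}. Its relation to the anomaly equation for closed $\Psi$ was found by Fei-Phong \cite{FP}.

\subsection{The straight five-brane}
On $(\mathbb C^2\setminus0)\times\mathbb C$, with coordinates $(v^1,v^2,z)$, put $\tau=-\log|v|^2$ and
\[
\Psi={\rm diag}(1,1,Z),\qquad \omega=Z\,\ddb|v|^2+i\,dz\wedge d\bar z .
\]
Then $d\Psi=0$ and $\Q(\Psi)=0$ whenever $Z(v)$ is harmonic. We need three such models, each with a weight $\varpi$:
\[
\begin{array}{lll}
\text{flat:}&Z=1,&\varpi=e^{\tau/2},\\
\text{neck:}&Z=1+ke^\tau,&\varpi=(1+e^{-\tau})^{-1/2}w(\tau),\\
\text{throat:}&Z=ke^\tau,&\varpi=1.
\end{array}
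\]
The neck is the solution of \cite{CHS}, and the other two are its limits as $\tau\to\mp\infty$. Accordingly, $\chi(\tau)$ and $\chi(\mu\tau)$ are read as $0$ on the flat model and as $1$ on the throat.

Let $\Delta_v=\sum_a\del_a\del_{\bar a}$, where indices $a,c$ run over $1,2$, and put
\[
L=\Delta_v+Z\del_z\del_{\bar z}=e^\tau\D,\qquad \D=\del_\tau^2-\del_\tau+\tfrac14\Delta_{S^3}+e^{-\tau}Z\,\del_z\del_{\bar z}.
\]
Write a variation $u$ of $\Psi$ as $b^{a\bar c}=u^{a\bar c}$, $n^a=u^{a\bar3}$, $q=u^{3\bar3}$. The linearization $\Q'$ and the operator $\mathcal P$ are both triangular:
\be\label{triangular}
\begin{aligned}
(\Q'u)^{a\bar c}&=Lb^{a\bar c},\\
(\Q'u)^{a\bar3}&=Ln^a-\del_zb^{a\bar c}\,\del_{\bar c}Z,\\
(\Q'u)^{3\bar3}&=Lq+b^{a\bar c}\del_a\del_{\bar c}Z-2\,{\rm Re}(\del_aZ\,\del_{\bar z}n^a),\\
(\mathcal PV)^a&=LV^a,\qquad(\mathcal PV)^3=LV^3-\del_aZ\,\del_{\bar z}V^a .
\end{aligned}
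\ee

Let $\Sigma$ denote the $3$-spheres on which $(\tau,z)$ is constant, and let $\langle\cdot\rangle$ be the average over $\Sigma$. With $dd^c=\ddb$, put
\[
\flux(\omega)=-\frac1{4\pi^2}\int_\Sigma d^c\omega .
\]
Then $\flux(q\,\ddb|v|^2)=e^{-\tau}\del_\tau\langle q\rangle$, so the neck and the throat have flux $k$. Let $I$ be integration of $4$-forms along $\Sigma$, normalized so that $I(\ddb\omega)=d\flux(\omega)$. On real $(2,2)$-forms it is given by
\be\label{fiberint}
I(\Gamma)=e^{-2\tau}\langle\Gamma^{3\bar3}\rangle\,d\tau+2\,{\rm Re}\big(e^{-\tau}\langle\Gamma^{3\bar c}v^c\rangle\,d\bar z\big).
\ee
Indeed, no other components contribute, and the constants are found by taking $\Gamma=\ddb(q\,\ddb|v|^2)$.

We say that a function on a model has \emph{order} $\nu$ if it is $O(\varpi Z^\nu)$. If $|u|_\Psi=O(\varpi)$, then $b$, $n$, $q$ have orders $0$, $\frac12$, $1$.

\begin{lem}\label{liouville}
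The following statements hold on each of the models.

{\rm(a)} Suppose $\D f=0$. If $f$ has order $\frac12$, or if $f$ has order $0$ or $1$ and $\langle f\rangle=0$, then $f=0$.

{\rm(b)} If $f(\tau,z)$ has order $1$ and $\D f=\chi(\tau)\del_\tau f$, then $f=0$.

{\rm(c)} Let $f(\tau,z)$ have order $0$, and put $f_\mu=\mu\chi(\mu\tau)f$. Suppose $|\D f-Sf_\mu|\leq\varpi$. If $\mu$ is small in terms of $\delta$, then $\mu|f|\leq C\varpi$ and $|df_\mu|\leq\delta\varpi$. In particular, $\D f=Sf_\mu$ implies $f=0$.

On the throat, the vanishing statements remain true with $\D$ replaced by $\D-t$, for any $t\geq0$.
\end{lem}

\begin{proof}
After expanding in spherical harmonics, we deal with scalar operators $\D'$ on $\mathbb R\times\mathbb C$. They are uniformly elliptic for the complete metric $d\tau^2+e^\tau Z^{-1}|dz|^2$, which has bounded curvature. Suppose that $B(\tau)>0$, that $B'/B$ and $f/B$ are bounded, and that $\D'B\leq-cB$ with $c>0$. The Omori-Yau maximum principle applied to $f/B$ then gives
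\be\label{barrier}
\sup|f/B|\leq\sup|\D'f/\D'B| .
\ee

We have $\D e^{\nu\tau}=(\nu^2-\nu)e^{\nu\tau}$, and $\frac14\Delta_{S^3}\leq-\frac34$ on non-constant harmonics. So (a) and (b) follow from (\ref{barrier}) with the following barriers. On the throat take $B=e^{\nu\tau}$. On the neck with $\nu=1$ take $B=e^{\tau/2}+e^\tau$. In all other cases take $B=e^{\tau/2}$. The last barrier also proves (c) on the flat model.

For (c) on the other models we need a gradient estimate. Bounded entire solutions of $\del_\tau^2f-\del_\tau f+k\del_z\del_{\bar z}f=0$ are constant, because the symbol vanishes only at the origin. By compactness, for each $\delta'>0$ there is therefore an $R$ such that
\[
|df|(x)\leq\delta'\sup_{B_R(x)}|f|+R\sup_{B_R(x)}|\D f|
\]
at all points of the throat, and at all points of the neck with $\tau\geq2R$. Let $M=\sup\mu|f|/\varpi$. Since $|\D f|\leq(1+2M)\varpi$, for small $\mu$ we obtain
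\be\label{grad}
|df_\mu|+|Sf_\mu-f_\mu|\leq C(\delta'+R\mu)(1+M)\varpi .
\ee
Let $B$ solve $B'+\mu\chi(\mu\tau)B=\varpi$, with $B(-\infty)=0$ on the neck and $B=1/\mu$ on the throat. Then $C^{-1}\varpi\leq B\leq C\varpi/\mu$. Since $\varpi'\leq\varpi/2$, we have $B''\leq(\frac12+C\mu)\varpi$, and so
\[
(\D-\mu\chi(\mu\tau))B=B''-\varpi\leq-\varpi/4 .
\]
Now (\ref{barrier}) and (\ref{grad}) give $M\leq C+C(\delta'+R\mu)(1+M)$. Choosing first $\delta'$ and then $\mu$ small proves (c).

For $\D-t$ on the throat, (a) and (b) follow from the same barriers. In (c), the symbol of $\D-t-\mu S$ has negative real part everywhere, so this operator has no bounded kernel.
\end{proof}

\section{A flow on the curve}

The form $\Omega$ identifies $\det N$ with $K_C$ and induces a holomorphic volume form $\Omega_N$ on the total space of $N$. We use coordinates $(v^1,v^2,z)$ on $N$ which are linear on the fibers and satisfy $\Omega_N=dv^1\wedge dv^2\wedge dz$. A metric $\gamma$ on $N$ then defines a metric $g=1/\det\gamma$ on $C$. If $\gamma$ is induced by $\hat\omega$, then so is $g$.

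For a block diagonal metric $G=(\gamma,\bH)$ on $N\oplus\bE|_C$, put
\[
\Theta=k\,g^{-1}\del_{\bar z}(\del_zG\,G^{-1}),\qquad \Delta=k\,g^{-1}\del_{\bar z}\nabla_z .
\]
We consider the parabolic system
\be\label{flow}
K:=\del_\tau G\,G^{-1}=\Theta+\phi,
\ee
with $G(0)$ induced by $(\hat\omega,\hat\bH)$. The forcing $\phi(\tau)$ is a block diagonal hermitian form. In (\ref{flow}) and below, it is turned into an endomorphism by $G$, and the traces of its blocks on $\bE$ are removed. Differentiating gives
\be\label{evol}
\del_\tau\log g=-\Tr K_N,\qquad \del_\tau\Theta=\Delta K+(\Tr K_N)\,\Theta .
\ee

\subsection{The unforced flow}
For $\phi=0$, the metric $g$ evolves by the K\"ahler-Ricci flow at speed $k$. The metric $G$ evolves by Donaldson's heat flow \cite{Don} with respect to $g(\tau)$. We mark this solution by a superscript $0$.

\begin{lem}\label{unforced}
The solution $G^0$ exists for all $\tau\geq0$, and
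\[
|\nabla^j\Theta^0|\leq C_j(\epsilon^{-2}+\tau)^{-1-j/2}.
\]
In genus at least two, $\int_0^\infty\sup_C|\Tr\Theta^0_N+(\epsilon^{-2}+\tau)^{-1}|\,d\tau\leq C$. In genus one, $\int_0^\infty\sup_C|\Theta^0|\,d\tau\leq C$.
\end{lem}

\begin{proof}
By parabolic scaling we may take $\epsilon=1$. In positive genus, the Ricci flow exists for all time, and the normalized flow converges exponentially fast in $C^\infty$ to a metric of constant curvature \cite{Ham}. This gives the statements about $\Tr\Theta^0_N=-\del_\tau\log g^0$. Donaldson's flow with respect to $g^0(\tau)$ exists for all time, as in \cite{Don}. It preserves the relation $g^0\det\gamma=1$, since the logarithm of the left side solves the heat equation.

In genus at least two, the maximum principle in (\ref{evol}) now gives $|\Theta^0|\leq C/(1+\tau)$.

In genus one, the bundles carry flat metrics \cite{NS}. These are stationary for any $g$, so $G^0$ stays uniformly equivalent to them by the maximum principle. For a holomorphic endomorphism $a$, the integral $\int_C\Tr(aF)$ does not depend on the metric, and hence vanishes. Thus $\Theta^0$ is orthogonal to $\ker\bar\del$, and $\|\Theta^0\|_{L^2}\leq C\|\bar\del\Theta^0\|_{L^2}$. By (\ref{evol}), $\Theta^0$ decays exponentially in $L^2$, and then uniformly.

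In both cases the derivative bounds are interior estimates for (\ref{evol}).
\end{proof}

\subsection{The forced flow}
Let $D$ denote derivatives in $(\tau,z)$, taken and measured with $(g^0,G^0)$. We define $S$ on $[1,\infty)\times C$ by using normal coordinates and radial parallel transport for $(g^0,G^0)$. By Lemma \ref{unforced} there are constants $c_j$ such that
\be\label{mollify}
|Sf|\leq2\sup|f|,\qquad|D^jSf|\leq c_j\sup(|Df|+\epsilon|f|)\quad(j\geq1),
\ee
where the suprema are taken over a unit ball.

Put $\eta=\epsilon^{1/10}$. Let $\mathcal K$ be the set of smooth forcings $\phi$ which vanish for $\tau\leq1/\mu$ and satisfy
\[
|\phi|\leq\eta w,\qquad|D^j\phi|\leq c_j\,\delta\eta w\quad(j\geq1).
\]
This is a compact convex subset of $C^\infty_{loc}$. From now on, all estimates are uniform in $\phi\in\mathcal K$.

\begin{lem}\label{forced}
For $\phi\in\mathcal K$, the solution of (\ref{flow}) exists for all time, and $G=(1+o(1))G^0$ uniformly. For $1\leq j\leq10$ we have
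\[
|\Theta|+|K|\leq\kappa:=C\mu^{-2}\eta(1+\tau)^{-19/20},\qquad |D^j\Theta|+|D^jK|\leq\kappa':=C\delta^{1/3}\eta w .
\]
\end{lem}

\begin{proof}
Put $\eta'=\mu^{-2}\eta$, so that $|D^j\phi|\leq C_j\eta'(1+\tau)^{-9/8}$. Write $G=e^yG^0$ and $g=e^fg^0$. At time $\tau$, consider backward parabolic cylinders of radius comparable to $R=(1+\tau)^{1/2}$ in the universal cover of $C$, rescaled to unit size. By Lemma \ref{unforced}, $(g^0,G^0)$ has bounded geometry on them. We argue by continuity, assuming that the parabolic $C^{2,1/4}$ norm of $y$ on these cylinders is at most $\sqrt{\eta'}$.

\smallskip
$\bullet$ \emph{The size of $y$.} By (\ref{evol}),
\[
\del_\tau f=\Delta f+(1-e^{-f})\Tr\Theta_N^0-\Tr\phi_N .
\]
In genus one, the maximum principle gives $|f|\leq C\eta'$. In higher genus the middle term is a damping, and we get
\[
|f|\leq C\eta'\int_0^\tau\Big(\frac{1+\epsilon^2t}{1+\epsilon^2\tau}\Big)^{1/16}(1+t)^{-9/8}\,dt\leq C\eta'(1+\epsilon^2\tau)^{-1/16}.
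\]
In both cases $\int_0^\infty\sup_C|f||\Theta^0|\,d\tau\leq C\eta'$. Donaldson's comparison of two metrics \cite{Don} gives
\[
(\del_\tau-\Delta)\Tr(e^y+e^{-y}-2)\leq C|y|\,(|f||\Theta^0|+|\phi|),
\]
and therefore $|y|\leq C\eta'$.

\smallskip
$\bullet$ \emph{The curvature.} On a rescaled cylinder the forcing has $C^{0,1/4}$ norm at most $CR^{9/4}\eta'(1+\tau)^{-9/8}=C\eta'$. The terms which are nonlinear in $y$ obey the same bound, by our assumption. The Schauder estimate gives $\|y\|_{C^{2,1/4}}\leq C\eta'$. This closes the continuity argument and proves long-time existence.

It also shows that $|\Theta|\leq C|\Theta^0|+C\eta'/(1+\tau)$. Since $(\epsilon^{-2}+\tau)^{-1}\leq\eta(1+\tau)^{-19/20}$, the first estimate follows. Interior estimates at unit scale, applied first to $y$ and then to (\ref{evol}), give $|D^jy|\leq C_j\eta'$ and $|D^j\Theta|\leq C_j\kappa$.

\smallskip
$\bullet$ \emph{The derivatives of the curvature.} For $\tau\leq1/\mu$ we have $G=G^0$, so fix a point at time $\tau_0\geq1/\mu$. Take a backward cylinder of radius $R\gg1$ about it, cut off at $\tau=0$. Let $\bar\kappa$ be the maximum of $\kappa$ on this cylinder, and suppose $R^2\bar\kappa\ll1$. Use normal coordinates and a radial unitary gauge at time $\tau_0$. Then (\ref{evol}) reads
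\[
(\del_\tau-k\del_z\del_{\bar z})\Theta=k\del_z\del_{\bar z}\phi+O(R^2\bar\kappa^2),
\]
and the derivatives of the error obey the same bound.

We multiply by a cutoff at scale $R$ and apply Duhamel's formula with the Euclidean heat kernel. In the main term, we put the derivatives either all on $\phi$ or all on the kernel. For space derivatives of order $j\geq1$ this gives
\[
|D^j\Theta|\leq C_j\Big(\eta\int_0^{\tau_0}\min(\delta,t^{-3/2})\,w(\tau_0-t)\,dt+\frac{\bar\kappa}R+R^3\bar\kappa^2+\epsilon^2\Big).
\]
Splitting at $t=\tau_0/2$ shows that the integral is at most $C(\delta^{1/3}+\mu^{1/2})w(\tau_0)$.

If $R=\tau_0^{1/4}$, the cylinder does not reach $\tau=0$, so the initial value term $\epsilon^2$ is absent. The two other terms are at most $C_\mu\eta\tau_0^{-23/20}$. This is less than $\delta\eta w(\tau_0)$ once $\tau_0$ exceeds some $T(\delta,\mu)$. For $\tau_0\leq T$ we take $R=\eta^{-1/5}$ instead, and the last three terms are $o(\eta)$. Time derivatives are obtained from (\ref{evol}), and the bounds for $K$ follow from (\ref{flow}).
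\end{proof}

\section{The approximate solution}

\subsection{Construction}
Fix $\phi\in\mathcal K$. We replace $G(\tau)$ by $G(\tau\chi(\tau))$, so that $G$ is defined on $\mathbb R$ and is constant for $\tau\leq2$. Since $K=\del_\tau G\,G^{-1}$ is small, the equation
\[
|v|^2_{\gamma(\tau)}=e^{-\tau}
\]
defines a smooth function $\tau$ on $N\setminus0$. The fibers of $(\tau,p):N\setminus0\to\mathbb R\times C$ are round spheres $\Sigma$ for $\gamma(\tau)$. So $\langle\cdot\rangle$, $\flux$ and $I$ make sense on $N\setminus0$.

Let $e$ be the horizontal lift of $\del_z$ for the Chern connection of $\gamma(\tau)$. For a self-adjoint endomorphism $P$ of $N$, put $P_v=\gamma(Pv,v)/|v|_\gamma^2$, and let $P^\sharp\in N\otimes\bar N$ be $P$ with an index raised. We define
\be\label{ansatz}
\Psi_N=\gamma^{-1}+\big(1+ke^\tau(1+\theta)\big)\det\gamma\;e\otimes\bar e,\qquad\theta=\Tr K_N-2(K_N)_v .
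\ee

We move forms from $N$ to $X$ by the normal exponential map, followed by projection to type $(2,2)$. Let $\Psi_0$ be equal to $\Psi_N$ for $|v|\leq2\epsilon^{-1/3}$ and to $\hat\Psi$ for $|v|\geq3\epsilon^{-1/3}$. In between we interpolate with $\chi(\epsilon^{1/3}|v|)$. Let $\omega_0$ be the corresponding metric.

Radial parallel transport identifies $(\bE,\hat\bH)$ near $C$ with the pull-back of its restriction to $C$. Let $\bH_0$ be given by the $\bE$-blocks of $G(\tau)$ for $\tau\geq0$, and by $\hat\bH$ elsewhere.

Finally, put $r=(1+e^{-\tau})^{1/2}$ on a tubular neighborhood of radius comparable to $1/\epsilon$. Extend $r$ to a function comparable to $1/\epsilon$ outside it, and put $\varpi=w/r$.

\subsection{Coordinates}\label{charts}
About any point of $C$ there are holomorphic coordinates $(v,z)$ on $X$ in which $C=\{v=0\}$, $\Omega=dv^1\wedge dv^2\wedge dz$, and $\hat\omega$ is the identity at the origin. They identify $X$ locally with $N$, holomorphically and preserving the volume forms. This identification differs from the exponential map by
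\be\label{transplant}
(v,z)\mapsto\big(v+O(\epsilon|v|^2),\ z+O(\epsilon|v|(|v|+|z|))\big),
\ee
with the corresponding bounds on derivatives. Similarly, holomorphic frames of $\bE$ differ from radially parallel ones by $O(\epsilon|v|)$.

\smallskip
$\bullet$ At a point with $1\leq|v|\leq3\epsilon^{-1/3}$ we rescale these coordinates by $r$. Then $\Psi_N$ differs from the neck model by $O(\epsilon r)$, with all derivatives. The same is true of $\hat\Psi$ and the flat model.

\smallskip
$\bullet$ At a point with $\tau=\tau_0\geq0$, there are holomorphic frames of $N\oplus\bE|_C$ in which
\be\label{normal}
G=1+P|z|^2+(\tau-\tau_0)K+O(\kappa'+\kappa^2)
\ee
in $C^8$ on bounded sets. Here $P=\Theta/k$ and $K$ are evaluated at the point. To obtain such frames, start from frames with $G=1+O(\kappa)$, and remove the harmonic part of $G(\tau_0)-1-P|z|^2$ by a holomorphic change of frame. If $\tau_0\leq1/\mu-1$, then $G=1+O(\epsilon^2)$ on the unit ball.

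We now dilate $v$ by $e^{\tau_0/2}$ and multiply $\Omega$ by $e^{\tau_0}$. This operation preserves the throat model. The metrics $G(\tau_0)$ and $G(0)$ differ by at most a factor $e^{o(1)\tau_0}$, so (\ref{transplant}) becomes the identity up to $O(\epsilon e^{-\tau_0/4})$. At the cost of this error, we may compute on $N$ instead of $X$.

\smallskip
It follows that $r^{-2}\omega_0$ is complete and has uniformly bounded geometry. Moreover, consider any sequence of points in $X\setminus C$, with $\epsilon\to0$. After passing to a subsequence, $(\Psi_0,\bH_0)$ converges near these points, in the rescaled coordinates, to one of four limits:
\begin{enumerate}
\item $(\hat\Psi,\hat\bH)$ on $X\setminus C$, if $\epsilon r$ is bounded below;
\item the flat model, if $r\to\infty$ and $\epsilon r\to0$;
\item the neck, if $\tau$ is bounded;
\item the throat, if $\tau\to\infty$.
\end{enumerate}
In the last three cases the limiting bundle metric is flat, and $\varpi$, after normalization, converges to the weight of the model. In the first case the limiting weight is comparable to ${\rm dist}(\cdot,C)^{-1}$.

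We let $\|\cdot\|_j$ be the supremum of $\varpi^{-1}$ times the $C^{j,1/2}$ norm in these unit-size charts. Thus a variation of $\Psi$ is measured relative to $\Psi_0$. The quantities $\Q(\Psi)$ and $\Lambda_\omega F$ are measured by $r^2|\cdot|_{\omega_0}$.

\subsection{The modified system}
Choose a space $\mathcal Z$ of closed real $(2,2)$-forms which vanish near $C$ and map isomorphically to $H^{2,2}(X,\mathbb R)$. Such a space exists by the hard Lefschetz theorem. Indeed, we can take products of two closed $(1,1)$-forms, supported near very ample divisors whose intersection misses $C$.

Choose also a smooth unitary connection on $\bE$ which is pulled back from $C$ near $C$. Let $\rho_{\rm ref}$ be its Chern-Weil form, which vanishes near $C$. Let $CS(\bH)$ be the real part of the Chern-Simons form relative to this connection, so that $d\,CS(\bH)=\rho(\bH)-\rho_{\rm ref}$. On $\{\tau\geq0\}$ we define a function of $(\tau,z)$ and a $(2,2)$-form by
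\[
\Phi=-\frac1{4\pi^2}\int_\Sigma\big(d^c\omega-CS(\bH)\big)-k,\qquad \Xi=\chi(\tau)\,e^{2\tau}\det\gamma\;e\otimes\bar e .
\]
By Stokes's theorem,
\be\label{dPhi}
d\Phi=I\big(\ddb\omega-\rho(\bH)\big).
\ee

Our unknown is $U=(u,s,\xi)$, where $u$ is a real $(2,2)$-form, $s$ is an $\bH_0$-self-adjoint endomorphism, and $\xi\in\mathcal Z$. With $\Psi=\Psi_0+u$ and $\bH=e^s\bH_0$, put
\[
\F_\phi(U)=\begin{bmatrix}\Q(\Psi)-\rho(\bH)-\xi-\Phi\,\Xi\\[2pt] -e^{-s/2}(i\Lambda_\omega F_\bH)e^{s/2}\\[2pt] \big(\epsilon^3\int_X(\Psi-\hat\Psi)\wedge\beta_l\big)_l\end{bmatrix}.
\]
Here $\beta_l$ is a basis of harmonic real $(1,1)$-forms, independent of $\epsilon$. We measure $u$ and $s$ by $\|\cdot\|_4$. We measure $\xi$ and the first two components of $\F_\phi$ by $\|\cdot\|_2$.

The integrals converge, since $|\Psi_0|_{\hat\omega}\leq Ce^{(1+o(1))\tau}$ on the end, while the $\hat\omega$-volume of $\{\tau\geq t\}$ is at most $C\epsilon^{-2}e^{-(2-o(1))t}$. The factor $\epsilon^3$ makes them uniformly bounded functionals of $u$. Since $\varpi\leq1$, the second derivative of $\F_\phi$ is uniformly bounded on a ball of fixed radius.

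The leading error of the approximate solution is linear in the forcing. It is given by
\[
\J\phi=\Big(e^\tau\phi_N^\sharp+ke^{2\tau}\big(3(\phi_N)_v-\Tr\phi_N\big)\det\gamma\;e\otimes\bar e,\ \ -\frac{\phi_\bE}{k+e^{-\tau}},\ \ 0\Big).
\]

\begin{lem}\label{error}
We have $\|\F_\phi(0)-\J\phi\|\leq C_1\delta^{1/3}\eta$, with $C_1$ independent of $\delta,\mu,\epsilon$.
\end{lem}

\begin{proof}
Where $\Psi_0=\hat\Psi$, the only error is $\rho=O(\epsilon^4)$, whose weighted norm is $O(\epsilon)$. For $1\leq|v|\leq3\epsilon^{-1/3}$, the weighted error is $O(\epsilon r^2)$, with a further $O(r^{-1})$ where we interpolate. Both are $O(\epsilon^{1/3})$. For $0\leq\tau\leq1/\mu-1$ the error is $O(\epsilon)$, and so is the third component of $\F_\phi(0)$. All these terms are $o(\eta)$.

In the remaining region we use (\ref{normal}). We make three simplifications: we compute on $N$, we drop the first $1$ in the parenthesis of (\ref{ansatz}), and we linearize at the throat model. The total error is
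\[
O(\epsilon e^{-\tau/4}+\kappa e^{-\tau}+\kappa'+\kappa^2).
\]
The second term has this size because the neck is itself an exact solution of flux $k$. Since $\tau\geq1/\mu-1$, the total is at most $C\delta^{1/3}\eta w$. The form $\rho$ and the integral of $CS$ over $\Sigma$ are quadratic, so they are included in this error.

It remains to compute the linear terms. Write $P,K$ for the $N$-blocks, and put $Y=P|z|^2+(\tau-\tau_0)K$. The linearization of (\ref{ansatz}) is
\[
b=-Y^\sharp,\qquad n^a=-Z\,\bar z\,(Pv)^a,\qquad q=Z(\Tr Y-Y_v+\theta),\qquad Z=ke^\tau .
\]
We use the identities
\[
\Delta_v\tau=-e^\tau,\qquad\Delta_v(Zv^a)=-e^\tau Zv^a,
\]
\[
\Delta_v(ZP_v)=e^\tau Z(\Tr P-2P_v)=-(P^\sharp)^{a\bar c}\del_a\del_{\bar c}Z,
\]
together with $\Delta_v(\tau f)=\tau\Delta_vf+e^\tau f$ for $f$ homogeneous of degree $-2$. The first line of (\ref{triangular}) becomes $e^\tau(K-kP)^\sharp$, and the second line vanishes. The third line becomes $e^\tau Z$ times
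\[
(\Tr K-K_v)+k(\Tr P-P_v)-2kP_v-2\theta=3(K-kP)_v-\Tr(K-kP).
\]
For the $\bE$-blocks, $-i\Lambda_\omega F=Z^{-1}LY=(kP-K)/k$. Since $K-kP=\phi$, these are the components of $\J\phi$.

Finally we check that the linear term of $\Phi$ vanishes. On a fiber of $N$, the variation of $\omega$ is
\[
Z\big(iY_{a\bar c}\,dv^a\wedge d\bar v^c+(\theta-Y_v)\,\ddb|v|^2\big).
\]
If $Y$ is constant, it only changes the flat metric on the fiber, and this does not affect the flux. The dependence of $Y$ on $\tau$ gives a term containing $d^c\tau$. On $\Sigma$, this term only sees the complex line orthogonal to $v$, and it contributes $k\langle(\Tr K-K_v)-K_v\rangle=0$. The term $\theta$ contributes $k\langle\theta\rangle=0$.
\end{proof}

\section{The linearized system}

On the end, let $b$ be the $N\otimes\bar N$ component of $u$ for the splitting defined by $e$. Using $G$, we regard $\langle b\rangle$ and $\langle s\rangle$ as hermitian forms on $N$ and $\bE|_C$ which depend on $\tau$. Put
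\[
\A U=\mu\chi(\mu\tau)\big(-\langle b\rangle,\langle s\rangle\big),\qquad \LL=D\F_\phi|_0+\J S\A .
\]

\begin{prop}\label{linear}
There is a constant $C_0$ with the following property. Given $\delta$, if $\mu$ and then $\epsilon$ are small enough, then $\LL$ is invertible, $\|\LL^{-1}\|\leq C_\mu$, and
\be\label{feedback}
|\A U|\leq C_0\|\LL U\|\,w,\qquad|D\A U|\leq\delta\|\LL U\|\,w .
\ee
\end{prop}

\begin{proof}
$\bullet$ \emph{The a priori estimate.} Suppose that along a sequence $\epsilon\to0$ we have $\|U\|=1$ and $\|\LL U\|\to0$. We first rescale and take a limit on $X\setminus C$. There the term coming from $\rho$ carries a factor $\epsilon^2$, so by Lemma \ref{identities} the limit solves $\Delta_{\bar\del}u=-\xi$.

The limit is $O({\rm dist}(\cdot,C)^{-1})$ and $C$ has real codimension $4$, so this equation holds weakly on $X$. Hence $[\xi]=0$, which gives $\xi=0$, and $u$ is harmonic. The third component of $\LL$ passes to the limit by the integrability noted above, and it gives $u=0$. Then $s$ is a bounded-order singular harmonic endomorphism, which extends over $C$ in the same way. It is therefore holomorphic, and it vanishes by stability.

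The principal part of $\LL$ is the Laplacian of $\omega_0$, apart from a small term coming from $\rho$. The non-local terms have order at most one. By the Schauder estimates and interpolation, there are points at which $\varpi^{-1}(|u|+|s|)$ is bounded below. By the previous paragraph, they fall under case (2), (3) or (4) of \S\ref{charts}. We obtain a non-zero limit $(u,s)$ on one of the models, in which $s,b,n,q$ have orders $0,0,\frac12,1$.

By (\ref{triangular}) and the definitions of $\J$ and $\A$, every entry $f$ of $b$ and $s$ satisfies
\be\label{damped}
\D f-S\big(\mu\chi(\mu\tau)\langle f\rangle\big)=0 .
\ee
Lemma \ref{liouville}(c) gives $\langle f\rangle=0$, and then part (a) gives $f=0$. Next $\D n^a=0$, so $n=0$. The variation of $\Phi$ is now $e^{-\tau}\del_\tau\langle q\rangle$, so the remaining equation is
\[
\D q=\chi(\tau)\,\del_\tau\langle q\rangle .
\]
Parts (b) and (a) give $q=0$. This is a contradiction, and so $\|U\|\leq C_\mu\|\LL U\|$.

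\smallskip
$\bullet$ \emph{Surjectivity.} Put $\LL_tU=\LL U-tr^{-2}(|\Omega|_{\omega_0}^{-1}u,\,s,\,0)$. The metric $r^{-2}\omega_0$ has bounded geometry, and $\log\varpi$ has bounded derivatives. By the resolvent estimate for its Laplacian, the first two components of $\LL_t$ form an invertible operator in $(u,s)$ for some large $t=t_0$. The space $\mathcal Z$ has the same dimension as the target of the third component, so $\LL_{t_0}$ has index zero.

On the throat model, the new term replaces $\D$ by $\D-kt$. By the last assertion of Lemma \ref{liouville}, the argument above shows that there is a $T$ such that, for small $\epsilon$ and $0\leq t\leq t_0$,
\[
\|U\|\leq C_\mu\Big(\|\LL_tU\|+\|\xi\|+\sup_{X\setminus\{\tau>T\}}\varpi^{-1}(|u|+|s|)\Big).
\]
The last two terms are compact. So $\LL_t$ is a continuous path of semi-Fredholm operators, and $\LL$ has index zero. Being injective, it is invertible.

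\smallskip
$\bullet$ \emph{The estimate (\ref{feedback}).} Consider a sequence $\epsilon\to0$ with $\|\LL U\|=1$, and any sequence of points with $\tau\geq1/\mu$. Since $\|U\|\leq C_\mu$, we can pass to a limit on the neck or on the throat. The entries of $\langle b\rangle$ and $\langle s\rangle$ then satisfy (\ref{damped}) with a right side bounded by $C\varpi$, where $C$ is independent of $\mu$. Lemma \ref{liouville}(c), applied with a fixed small multiple of $\delta$, gives strict forms of both inequalities in the limit. Hence (\ref{feedback}) holds for small $\epsilon$.
\end{proof}

\section{Solving the system}

\subsection{Fixed point argument}
For $\phi\in\mathcal K$, consider the equation
\be\label{fixed}
\F_\phi(U)+\J S\A U=\J\phi .
\ee
It has the form $\LL U=\J\phi-\F_\phi(0)+O(\|U\|^2)$. By Lemma \ref{error}, Proposition \ref{linear} and the contraction mapping principle, it has a unique solution $U_\phi$ in a ball whose radius is independent of $\epsilon$. This solution satisfies
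\[
\|U_\phi\|\leq C_\mu\eta,\qquad\|\LL U_\phi\|\leq C_1\delta^{1/3}\eta+C_\mu\eta^2\leq2C_1\delta^{1/3}\eta .
\]
Now fix $\delta$ so small that $16(C_0+1)C_1\delta^{1/3}\leq1$. Then (\ref{mollify}) and (\ref{feedback}) show that $S\A U_\phi\in\mathcal K$.

The map $\phi\mapsto S\A U_\phi$ is continuous on $\mathcal K$. Indeed, if $\phi_i\to\phi$, then the solutions of (\ref{flow}) converge on bounded time intervals. Every local limit of the $U_{\phi_i}$ is then a small solution of (\ref{fixed}) for $\phi$, and so equals $U_\phi$.

By the Schauder-Tychonoff theorem, there is a $\phi\in\mathcal K$ with $\phi=S\A U_\phi$. For this $\phi$, equation (\ref{fixed}) says that $\F_\phi(U_\phi)=0$. Thus $\bH$ is Hermitian-Yang-Mills with respect to $\omega$, and
\be\label{modified}
\Q(\Psi)=\rho(\bH)+\xi+\Phi\,\Xi .
\ee

\subsection{The conformally balanced equation}

\begin{prop}
For small $\epsilon$, this solution has $d\Psi=0$, $\Phi=0$ and $\xi=0$.
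\end{prop}

\begin{proof}
Let $V=\Div\Psi$. The forms $\rho$ and $\xi$ are closed, and $\xi$ vanishes on the end. So Lemma \ref{identities}, (\ref{dPhi}) and (\ref{modified}) give the homogeneous system
\be\label{constraint}
\mathcal P_\Psi V=\Div(\Phi\,\Xi),\qquad d\Phi=I(\mathcal G(V))+\Phi\,I(\Xi).
\ee
By (\ref{fiberint}), $I(\Xi)=\chi(\tau)(d\tau+o(1))$.

In this proof we use the weight $r^{-1}$ in place of $\varpi$. The norms of $V$ and $\Phi$ are then finite, and the barriers in Lemma \ref{liouville}(a),(b) still apply. The second equation in (\ref{constraint}) gives
\[
\del_\tau\Phi=(1+o(1))\chi\,\Phi+O(\|V\|_1).
\]
Since $\Phi$ is bounded, we can integrate from $\tau=\infty$ to get $|\Phi|\leq C\|V\|_1$. Using the second equation again, $\|\Phi\|_1\leq C\|V\|_1$. The first equation, the Schauder estimates and interpolation now give $\|V\|_2\leq C\sup r|V|$, where $|V|$ is measured in the unit-size charts.

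Suppose that $V\neq0$ along a sequence $\epsilon\to0$. Divide $(V,\Phi)$ by $\sup r|V|$, and take a limit at points where half of the supremum is attained. We get a solution with $V\neq0$ of the linearization of (\ref{constraint}) on one of the four limits of \S\ref{charts}. The quadratic term of $\mathcal G$ disappears because the original $V$ tends to zero.

On $X\setminus C$, the limit solves $\bar\del^\dagger\bar\del V=0$. It extends to a holomorphic vector field on $X$, so it vanishes.

On a model, $V^a$ has order $\frac12$ and $V^3$ has order $1$. The only non-zero component of $\Xi$ is $\Xi^{3\bar3}=\chi e^{2\tau}$. By (\ref{triangular}), $\D V^a=0$, and so $V^a=0$. The last component satisfies
\[
\D V^3=\chi\,e^\tau\del_{\bar z}\Phi .
\]
Lemma \ref{liouville}(a) shows that $V^3=\langle V^3\rangle$. Now $\mathcal G(V)^{3\bar c}=-\del_cV^3$, so (\ref{fiberint}) gives $\del_{\bar z}\Phi=e^{-\tau}\del_\tau V^3$. Therefore $\D V^3=\chi\,\del_\tau V^3$, and $V^3=0$ by Lemma \ref{liouville}(b).

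This contradiction shows that $V=0$ for small $\epsilon$, and hence $\Phi=0$. It follows that on $X\setminus C$,
\[
d\big(d^c\omega-CS(\bH)\big)=\rho_{\rm ref}+\xi,\qquad\int_\Sigma\big(d^c\omega-CS(\bH)\big)=-4\pi^2k .
\]
Every class in $H^2(X,\mathbb R)$ contains a form $\beta$ which is pulled back from $C$ near $C$. Stokes's theorem gives $\int_X(\rho_{\rm ref}+\xi)\wedge\beta=4\pi^2k\int_C\beta$. On the other hand, by (\ref{anomaly}),
\[
[\rho_{\rm ref}]=8\pi^2(c_2(X)-c_2(E))=4\pi^2k\,[C].
\]
Thus $[\xi]=0$, and so $\xi=0$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{end}}
We now have $d\Psi=0$ and $\ddb\omega=\Q(\Psi)=\rho(\bH)$, so the system holds on $X\setminus C$. The solution is smooth, as one sees by applying the Schauder estimates alternately to the equations for $\bH$ and for $\Psi$. Since $\|U\|=o(1)$, we have $\omega=(1+o(1))\omega_0$ uniformly, and so $\omega$ is complete.

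The metric defined by (\ref{ansatz}) is the sum of $p^*g$ and $(1+ke^\tau(1+\theta))\omega_\gamma$. By Lemma \ref{forced}, $\theta=o(1)$ and $g=(1+o(1))g^0$. After rescaling by $\epsilon^2$, this gives the formula in Theorem \ref{end}. The convergence on compact sets also follows from $\|U\|=o(1)$.

It remains to extend the equations across $C$. Fix $\epsilon$. The level sets of $\tau$ have $\omega$-volume $O(1+\tau)$. A smooth form $\beta$ on $X$ satisfies
\[
|\beta-p^*(\beta|_C)|_\omega=O(e^{-\tau/4}).
\]
In particular, smooth forms of degree at least $3$ decay exponentially, and so $\omega$ is integrable on $X$. Next, $|\Psi|_\omega=O(e^{-\tau})$. Hence $\Psi$ is integrable and is closed as a current. Its class is $[\hat\Psi]$, by the third component of $\F_\phi$.

The curvature satisfies $|F_\bH|_\omega=O(\tau^{-19/20})$. For a smooth $2$-form $\beta$, the integrals of $|\beta|_\omega$ over the level sets are bounded. So $\Tr R_h\wedge R_h$ and $\Tr F_H\wedge F_H$ are integrable on $X$. Also $\int_\Sigma CS(\bH)\to0$ as $\tau\to\infty$, and therefore $\flux(\omega)\to k$.

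For a smooth $(1,1)$-form $\beta$, we integrate by parts twice on the complement of $\{\tau>t\}$ and let $t\to\infty$. The boundary term $\omega\wedge d^c\beta$ tends to zero, and the boundary term $d^c\omega\wedge\beta$ produces the flux. We obtain
\[
\int_X\omega\wedge\ddb\beta=\int_X\rho(\bH)\wedge\beta-4\pi^2k\int_C\beta .
\]
Since $4\pi^2k=8\pi^2m$, this is (\ref{sys2}). \qed

\section{Further remarks}

\subsection{Examples}
Suppose that $c_2(X)-c_2(E)=\sum m_jA_jB_j$, where $m_j>0$ and $A_j,B_j$ are very ample. General complete intersections in the classes $A_jB_j$ are smooth, connected and disjoint. Their canonical bundles are ample by adjunction, so Theorem \ref{main} applies.

For instance, let $X$ be a smooth quintic with hyperplane class $A$, so that $c_2(X)=10A^2$. The theorem applies to every stable bundle with $c_1(E)=0$ and $c_2(E)=aA^2$, where $a<10$ is an integer. The results of \cite{AGF,CPY} require $a=10$.

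To obtain an explicit bundle, let $\pi:X\to\mathbb P^3$ be the projection from a point outside $X$, and let $E$ be the pull-back of a null correlation bundle. Then $c_1(E)=0$ and $c_2(E)=A^2$. Since $\pi_*\mathcal O_X=\bigoplus_{j=0}^4\mathcal O(-j)$, the bundle $E$ has no sections. It has rank two and ${\rm Pic}(X)=\mathbb ZA$, so it is stable. We may take $W$ to be a smooth intersection of $X$ with two cubics, which is a curve of genus $136$.

\subsection{Rational curves}\label{rational}
Let $C$ be a $(-1,-1)$-curve. A neighborhood of $C$ is biholomorphic to a neighborhood of the zero section in $\mathcal O(-1)^{\oplus2}$ \cite{Grauert}. With $t=\log|v|^2$, we have $dd^ct=\sigma_1+\sigma_2$. Here $\sigma_1$ and $\sigma_2$ are Fubini-Study forms, pulled back from $C$ and from the second factor of $\mathbb P(N)=C\times\mathbb P^1$. We measure forms with the cylindrical metric $\sigma_1+\sigma_2+dt\wedge d^ct$.

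\begin{prop}
There is no hermitian metric $\omega$ on a punctured neighborhood of $C$ such that $|\ddb\omega|\to0$ and $\flux(\omega)\to k>0$ uniformly as $t\to-\infty$.
\end{prop}

\begin{proof}
Let $f_j(t)$ be the integral of $d^c\omega\wedge\sigma_j$ over a level set of $t$. Since $\int_C\sigma_1=2\pi$, we have $f_1\to-8\pi^3k$. By Stokes's theorem, $f_1+f_2$ is, up to sign, the integral of $dd^c\omega\wedge d^ct$, which tends to zero. Thus $f_2\to8\pi^3k$.

Let $a(t)>0$ be the integral of $\omega\wedge\sigma_2\wedge d^ct$ over a level set. Then
\[
a(t_2)-a(t_1)=\int_{t_1}^{t_2}f_2\,dt+\int_{\{t_1<t<t_2\}}\omega\wedge\sigma_1\wedge\sigma_2\geq\int_{t_1}^{t_2}f_2\,dt .
\]
This forces $a(t_1)\to-\infty$ as $t_1\to-\infty$, which is impossible.
\end{proof}

So the extinction of the Ricci flow on $\mathbb P^1$ reflects an obstruction in the equation itself. Along a $(-1,-1)$-curve, there is no five-brane end on which the curvature terms of (\ref{sys2}) decay in this sense.

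\end{document}
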